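\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[a4paper,margin=2cm]{geometry}
\newcommand\GF{\operatorname{GF}}
\newcommand\rk{\operatorname{rank}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\title{Testing for a fixed pivot-minor in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every fixed graph $H$, one can decide in polynomial time whether an input graph has a pivot-minor isomorphic to $H$. Equivalently, even binary delta-matroids can be tested for any fixed minor in polynomial time. This answers a question of Oum. The main step is a unique linkage theorem for pivot-minors: every large well-linked set contains a vertex that can be removed in either of the two possible ways without losing a given pivot-minor.
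\end{abstract}

\section{Introduction}
Bouchet~\cite{Bouchet} showed that minors of even binary delta-matroids correspond to pivot-minors of their fundamental graphs. These delta-matroids include binary matroids, the delta-matroids of circle graphs, and the graphic delta-matroids studied by Oum and by Lee and Oum~\cite{LO}. Much of the work on them aims to extend the graph minor theory of Robertson and Seymour to pivot-minors.

Robertson and Seymour~\cite{RS13} proved that a fixed graph minor can be detected in polynomial time. Oum~\cite[Question 7]{OumSurvey} asked whether this holds for pivot-minors. Dabrowski et al.~\cite{DDJ} proved that the problem is NP-complete if $H$ is part of the input. They gave polynomial-time algorithms for stars, for induced subgraphs of $P_3+tP_1$, and for all graphs on at most four vertices other than $K_4$ and $C_3+P_1$, which they left open. Our first theorem settles the question for all graphs.

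\begin{theorem}\label{thm:test}
For every graph $H$, there is a deterministic polynomial-time algorithm that decides whether an input graph has a pivot-minor isomorphic to $H$.
\end{theorem}

It follows that every minor-closed class of even binary delta-matroids with finitely many forbidden minors can be recognized in polynomial time from a fundamental graph.

Our second theorem is the structural reason for the first. There are two ways $G\setminus v$ and $G/v$ to remove a vertex $v$ when taking pivot-minors. A set $X$ of vertices is \emph{well-linked} if $\rho_G(Z)\ge\min\{|X\cap Z|,|X-Z|\}$ for all $Z\subseteq V(G)$, where $\rho_G$ is the cut-rank function. See Section~\ref{sec:prelim} for definitions.

\begin{theorem}\label{thm:flex}
For every $k$, there exists $\mu$ with the following property. If $H$ is a $k$-vertex pivot-minor of $G$ and $X\subseteq V(G)-V(H)$ is a well-linked set with $|X|\ge\mu$, then for some $x\in X$, both $G\setminus x$ and $G/x$ have $H$ as a pivot-minor.
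\end{theorem}

Graphs of large rank-width have large well-linked sets~\cite{OS}. So the graphs that are minimal under vertex deletion subject to having a pivot-minor isomorphic to $H$ have bounded rank-width. There are infinitely many such graphs already for $H=K_4$~\cite{DDJ}.

Theorem~\ref{thm:flex} is an analogue of the unique linkage theorem of Robertson and Seymour~\cite{RS21}. For matroids over a finite field, the corresponding bound on branch-width is the bounded canopy conjecture (see~\cite{MWZ}), and Geelen, Gerards, and Whittle have announced a minor theory based on a structure theorem (see~\cite{GGW}). Binary matroids correspond to the bipartite case of our setting. For vertex-minors, Barabash et al.~\cite{BGM} proved an irrelevant vertex theorem and gave a testing algorithm for apex circle graphs. We know of no structure theorem for pivot-minors, and our proof uses neither a structure theorem nor a grid theorem. It does use compactness, so it gives no explicit bound on $\mu$ or on the exponent in Theorem~\ref{thm:test}, which depends on $H$.

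Section~\ref{sec:prelim} reviews pivot-minors and restates Theorem~\ref{thm:flex} for labelled graphs. Section~\ref{sec:cells} develops homogeneous sequences and their decoders. In Section~\ref{sec:fork}, we show that an infinite path in a fragile decoder cannot branch, and in Section~\ref{sec:path}, that it cannot exist. We prove Theorem~\ref{thm:flex} in Section~\ref{sec:flex} and Theorem~\ref{thm:test} in Section~\ref{sec:alg}.

\section{Preliminaries}\label{sec:prelim}
Graphs are simple, and all linear algebra is over $\GF(2)$. We write $A$ for the adjacency matrix of the graph under discussion.

\subsection{Pivot-minors and cut-rank}
A set $K\subseteq V(G)$ is \emph{nonsingular} if $A[K]$ is nonsingular. In this case, $G*K$ is the graph of the principal pivot $A*K$. Its adjacency matrix outside $K$ is the Schur complement of $A[K]$. A set $K'$ is nonsingular in $G*K$ if and only if $K\triangle K'$ is nonsingular in $G$, and then $(G*K)*K'=G*(K\triangle K')$. The graphs $G*K$ are \emph{pivot-equivalent} to $G$, and their induced subgraphs are the \emph{pivot-minors} of $G$.

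Let $G/v=(G*\{v,w\})\setminus v$ for a neighbor $w$ of $v$, and $G/v=G\setminus v$ if $v$ is isolated. Up to pivot-equivalence, the pivot-minors of $G$ on $V(G)-\{v\}$ are $G\setminus v$ and $G/v$; see~\cite[Section 2]{DDJ}.

The \emph{cut-rank}, or \emph{order}, of $Z\subseteq V(G)$ is $\rho_G(Z)=\rk A[Z,V(G)-Z]$. This function is symmetric, submodular, and invariant under pivoting. For disjoint sets $X$, $Y$, let $\kappa_G(X,Y)$ be the minimum of $\rho_G(Z)$ over $X\subseteq Z\subseteq V(G)-Y$.

\begin{lemma}[Oum~\cite{Oum05}]\label{lem:link}
Let $v$ be a vertex of $G$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $(X,X')$ and $(Y,Y')$ are partitions of $V(G)-\{v\}$, then
$\rho_G(X\cap Y)+\rho_G(X'\cap Y')\le\rho_{G\setminus v}(X)+\rho_{G/v}(Y)+1$.
\item If $X$, $Y$ are disjoint and $v\notin X\cup Y$, then $\kappa_G(X,Y)$ is preserved in $G\setminus v$ or $G/v$.
\end{enumerate}
\end{lemma}

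\begin{lemma}\label{lem:block}
Let $M=\left(\begin{smallmatrix}A_0&\Lambda B_1\\ B_2\Lambda'^T&B_3\end{smallmatrix}\right)$, where $\Lambda$ and $\Lambda'$ have $r$ columns. Let $\mathcal R=\{(\alpha\Lambda,\beta):\alpha A_0=\beta\Lambda'^T\}\subseteq\GF(2)^{2r}$. Then $\rk M-\rk(A_0\ \Lambda)$ depends only on $\mathcal R$, $B_1$, $B_2$, and $B_3$.
\end{lemma}
\begin{proof}
The left nullity of $M$ is that of $(A_0\ \Lambda)$ plus the dimension of $\{(a,\gamma):(a,\gamma B_2)\in\mathcal R,\ aB_1=\gamma B_3\}$.
\end{proof}

\subsection{Neutral sets}
Fix $k$ and let $\Sigma=\GF(2)^k$. A \emph{labelled graph} is a graph $G$ with a map $\ell:V(G)\to\Sigma$. We regard $\ell(v)$ as the neighborhood of $v$ in a set $T$ of $k$ additional vertices, and write $G^+$ for the graph on $V(G)\cup T$. A nonempty finite set $K\subseteq V(G)$ is \emph{neutral} if there is $z:K\to\Sigma$ such that
\[A[K]z=\ell|_K\quad\text{and}\quad\sum_{v\in K}\ell(v)\otimes z(v)=0.\]
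A vertex is \emph{essential} if it is in no neutral set, and $G$ is \emph{fragile} if all its vertices are essential.

Two adjacent vertices with the same label form a neutral set. So do the vertices of an induced matching $uw$, $u'w'$ with $\ell(u)=\ell(u')$ and $\ell(w)=\ell(w')$.

\begin{lemma}\label{lem:neutral}
A nonempty nonsingular set $K$ is neutral if and only if $(G^+*K)[T]=G^+[T]$. A vertex is in a neutral set if and only if it is in a nonsingular neutral set or is isolated in $G^+$.
\end{lemma}
\begin{proof}
The first statement is the formula for the Schur complement. A vertex isolated in $G^+$ is neutral by itself.

Let $v$ be in a neutral set $K$. If $v$ has a neighbor in $K$, then extend this edge to a maximal nonsingular set $K'\subseteq K$. The Schur complement of $A[K']$ in $A[K]$ is zero, so $A[K]z'=\ell$ has a solution supported in $K'$. Since $\ell^Tz'=z^TAz'=z^T\ell=0$, the set $K'$ is neutral. If $v$ has no neighbor in $K$, then $\ell(v)=0$, and $\{v,w\}$ is neutral for each neighbor $w$ of $v$.
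\end{proof}

In particular, pivoting on a nonsingular neutral set preserves the set of essential vertices. We will prove the following form of Theorem~\ref{thm:flex}.

\begin{proposition}\label{prop:main}
For every $k$, there exists $\mu$ such that no labelled graph $G$ has a set $X$ of at least $\mu$ essential vertices with $\rho_G(Z)\ge\min\{|X\cap Z|,|X-Z|\}-k$ for all $Z$.
\end{proposition}

\subsection{Hyperfinite graphs}
A \emph{hyperfinite} object is an ultraproduct of finite objects over a nonprincipal ultrafilter on $\mathbb N$. Sets and functions on such objects are internal, except for sequences indexed by $\mathbb N$. Statements about finite objects transfer to hyperfinite ones and back, and we use countable saturation freely. The words finite and infinite keep their usual meanings.

\begin{lemma}\label{lem:sep}
Every infinite family of $\GF(2)$-valued functions on a set contains $f_1,f_2,\ldots$ for which there are points $t_1,t_2,\ldots$ with $f_m(t_m)\ne f_{m'}(t_m)$ whenever $m<m'$.
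\end{lemma}
\begin{proof}
Choose a point $t_1$ at which the functions disagree. Keep infinitely many that agree there, let $f_1$ take the other value, and repeat.
\end{proof}

\section{Cells and homogeneous sequences}\label{sec:cells}
\subsection{Plays}
A \emph{frame} is a vector space $U$ with a bilinear form $F$ and a linear map $\ell:U\to\Sigma$. Let $q(y)=F(y,y)$ and $Q(y,y')=F(y,y')+F(y',y)$. Vectors $y$, $y'$ are \emph{adjacent} if $Q(y,y')=1$ and \emph{orthogonal} otherwise.

A \emph{cell} is a graph $K$ in which each vertex $u$ has a vector $y_u\in U$ and the label $\ell(y_u)$. Let
\[D(u,v)=A(u,v)+F(y_u,y_v).\]
Then $D(u,v)+D(v,u)=Q(y_u,y_v)$ and $D(u,u)=q(y_u)$. We draw an \emph{arrow} $u\to v$ if $D(u,v)=1$, and we count loops as directed cycles. We say $u$ \emph{precedes} $v$ if $v\to u$ is the only arrow between them. A cell is \emph{reversible} if $D$ is nonsingular. The \emph{concatenation} of cells $K_1,K_2,\ldots$ is obtained from their disjoint union by joining $u\in K_i$ to $v\in K_j$, for $i<j$, when $F(y_u,y_v)=1$.

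A \emph{state} is a linear map $\varphi:U\to\Sigma$. A \emph{move} on $K$ from $\varphi$ is a map $z:K\to\Sigma$ with $(Dz)(u)=\varphi(y_u)$ for all $u$. Its \emph{total} is $\xi=\sum y_u\otimes z(u)$, and it leads to the state $\varphi+Q(\cdot,\xi)$. A \emph{play} is a sequence of successive moves, and its total is the sum of their totals.

\begin{lemma}\label{lem:play}
Let $z$ be a $\Sigma$-valued function on the concatenation of $K_1,\ldots,K_n$ and let $\zeta=\sum y_u\otimes z(u)$. Then $Az=\ell$ if and only if the restrictions of $z$ to the cells form a play from $\ell+F(\cdot,\zeta)$. If in addition $(\ell\otimes1)\zeta=0$, then the concatenation is neutral.
\end{lemma}
\begin{proof}
For $u\in K_i$, we have $(Az)(u)=F(y_u,\zeta)+Q(y_u,\xi)+(Dz|_{K_i})(u)$, where $\xi$ is the total on $K_1,\ldots,K_{i-1}$.
\end{proof}

\begin{lemma}\label{lem:rev}
Let $U$ be a finite frame.
\begin{enumerate}[label=\rm(\roman*)]
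\item A shortest directed cycle through a given vertex of a cell induces a reversible cell.
\item For a reversible cell and a state $\varphi$, adding to $\xi$ the total of the unique move from $\varphi+Q(\cdot,\xi)$ defines a permutation of $U\otimes\Sigma$.
\item In a concatenation of infinitely many reversible cells, some finite union of cells is neutral.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the cycle gives the only nonzero term of $\det D$. In (ii), the new state $\varphi'$ determines the move, since $(D^Tz)(u)=\varphi'(y_u)$. For (iii), take $\varphi=\ell$. Infinitely many cells give the same permutation, and so a suitable number of them give a play with total $0$.
\end{proof}

\subsection{Homogeneous sequences}
Let $S$ be a countable set of \emph{letters}, each letter $s$ being a sequence $s^1,s^2,\ldots$ of vertices of a labelled graph, called its \emph{copies}. We say $S$ is \emph{homogeneous} if, for all $s,t\in S$ and all large $m$, $m'$, the labels of $s^m$ and $t^{m'}$ and their adjacency and equality depend only on $s$, $t$, and the sign of $m-m'$. By Ramsey's theorem, we can arrange this by passing to a subsequence, and we always do the same for any other relations and finite colorings in use. We identify letters that are eventually equal. An \emph{extension} is obtained by adding letters and passing to a homogeneous subsequence.

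A letter is \emph{constant} if its copies are eventually equal, and \emph{moving} otherwise. Let $F(s,t)=A(s^m,t^{m'})$ for large $m<m'$. This defines a frame with basis $S$, and $D(s,t)=A(s^m,t^m)+F(s,t)$ defines arrows on $S$. No arrow meets a constant letter. The copies of a finite set of moving letters eventually form a concatenation of identical cells. So Lemma~\ref{lem:rev} gives the following.

\begin{lemma}\label{lem:acyclic}
A letter whose copies are essential lies on no directed cycle.
\end{lemma}

The next proof adapts the gridding argument of Huczynska and Vatter~\cite{HV}. We use a theorem of Gy\'arf\'as and Lehel~\cite{GL}: if a finite family of axis-parallel rectangles has no $n$ members whose projections on each axis are pairwise disjoint, then all members can be met by a number of axis-parallel lines bounded in terms of $n$.

\begin{lemma}\label{lem:classes}
A hyperfinite fragile graph has a partition into finitely many linearly ordered \emph{classes} such that every neighborhood meets every class in an initial or final segment.
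\end{lemma}
\begin{proof}
Start with the partition by labels, and treat the labels $\beta$ one at a time. Suppose that a part $C$ has a total preorder for which the neighborhoods of the vertices with treated labels are segments, and these vertices distinguish every two inequivalent members. By fragility, the neighborhoods of the members of $C$ among the vertices of label $\beta$ are nested. This gives a second total preorder, and the two together place $C$ in the plane.

Call a rectangle \emph{bad} if it contains both a strictly increasing pair and a strictly decreasing pair. Suppose that infinitely many bad rectangles have disjoint projections. We may assume they form a sequence that is monotone in both coordinates. In each, choose $u$, $u'$ such that $u$ is nearer to the earlier rectangles in the first coordinate and $u'$ is nearer in the second. Choose vertices $w$, $w'$ that distinguish $u$ from $u'$ in the respective preorders. In a homogeneous subsequence, each of $u,w,u',w',u$ precedes the next, contradicting Lemma~\ref{lem:acyclic}.

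So finitely many lines meet all bad rectangles. Split $C$ according to these lines and the regions between them. In each new part, the two preorders have a common total refinement after possibly reversing one. This completes the induction.
\end{proof}

\subsection{Decoders}
A \emph{decoder} is a set $S$ of labelled letters with a map $F:S\times S\to\GF(2)$ vanishing on the diagonal. We view it as a frame with basis $S$, and as a graph under adjacency of vectors. A word over $S$ defines a concatenation of one-vertex cells, which is a letter graph in the sense of Petkov\v sek~\cite{Pet}. The decoder is \emph{fragile} if all these labelled graphs are fragile. A move on a letter $s$ is allowed exactly when $\varphi(s)=0$. It adds an arbitrary $z\in\Sigma$ to the values at the neighbors of $s$, and we say that it \emph{fires} $s$ with $z$.

Let $P$ be an induced path in a fragile decoder. We identify its letters with the members of an interval of integers, possibly hyperfinite, and call them \emph{positions}. A position $i$ has two \emph{ends} $(i,-)$ and $(i,+)$, with \emph{rows} $r_{(i,-)}=F(i,\cdot)$ and $r_{(i,+)}=F(\cdot,i)$. These functions on $P$ differ exactly at $i\pm1$.

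A \emph{limit} of $P$ is a homogeneous family consisting of finitely many sequences of positions and all translates of the moving ones. The translates of a moving letter form a \emph{pass}. Let $F_\infty(s,t)=F(s^m,t^{m'})$ for large $m<m'$. Adjacency in a limit refers to $F_\infty$.

\begin{lemma}\label{lem:limit}
The moving letters of a limit form a fragile decoder in which every pass is an induced path. Moreover, we can order the passes, and on each pass call one sign \emph{early} and the other \emph{late}, so that the following holds. Order copies and their ends in \emph{time}: first by the index $m$, then by pass, and on one pass put early ends before letters and letters before late ends. Then for an end $e$ of $s^m$, with $s$ moving and $m$, $m'$ large,
\begin{equation}\label{eq:time}
r_e(t^{m'})=\begin{cases}F_\infty(t,s)&\text{if $t$ is constant or $t^{m'}$ is earlier than $e$,}\\ F_\infty(s,t)&\text{otherwise.}\end{cases}
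\end{equation}
\end{lemma}
\begin{proof}
Every word of the limit is realized by a word of $P$, so the limit is fragile. Given a word in the moving letters, write its $m$-th copies one after another for $m=1,2,\ldots$. Lemma~\ref{lem:acyclic} shows that the resulting arrows on the word form no directed cycle.

Interchanging two consecutive letters of a pass in the word changes their adjacency in each cell. So exactly one arrow joins them, and the interchange reverses it. For all other pairs, the arrows do not depend on the word. By choosing the word, we can therefore direct any subpaths of distinct passes as we wish. It follows that no arrow joins nonconsecutive letters of a pass, and that the arrows between passes are consistent with a linear order of the passes.

On each edge of a pass, $F_\infty$ agrees either with $F$ on the $m$-th copies or with its transpose. If the two alternatives occur on edges $s_{-1}s_0$ and $s_0s_1$, then the word $s_0s_{-1}s_1s_0$ gives a directed $4$-cycle. So one alternative holds on the whole pass, and we call $+$ late in the first case and early in the second. Finally, $s^m$ and $t^{m'}$ are not consecutive positions when $m\ne m'$ or $t$ is constant. This proves \eqref{eq:time}.
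\end{proof}

\section{Excluding forks}\label{sec:fork}
In this section, $P=(s_i)_{i\in\mathbb Z}$ is an induced path in a fragile decoder, and every letter has finitely many neighbors on $P$. We show that a branch leaving $P$ would let us fire long sums of letters, and that this contradicts fragility.

\begin{lemma}\label{lem:support}
Let $\epsilon\in\{0,1\}$ and $b_j=s_{2j-1}+\epsilon s_{2j}$. Let $\lambda$ be a linear map from the span of $P$ to a finite space. Then there are arbitrarily large $j<j'$ such that $y=b_{j+1}+\dots+b_{j'}$ satisfies $\lambda(y)=0$ and $F(s_i,y)=1$ for infinitely many $i>0$.
\end{lemma}
\begin{proof}
Suppose not, and take a limit of the sequence $(s_{2m})_m$. In its pass, every sum $y$ of the given form with $\lambda(y)=0$ satisfies $F_\infty(y,\cdot)=0$. Take a limit of this pass in the same way. There every such $y$ is orthogonal to the whole pass. But such a sum exists by the pigeonhole principle, and it has a neighbor by Lemma~\ref{lem:limit}.
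\end{proof}

A state is \emph{roomy} if it has infinitely many zeros on each tail of $P$. Plays preserve this property. A vector $y$ is \emph{playable} if, for every roomy $\varphi$ and every $z$ with $\varphi(y)=q(y)z$, there is a play from $\varphi$ with total $y\otimes z$. We call such a play \emph{firing} $y$ with $z$. A \emph{generator} is a playable vector with $q(y)=0$. Every letter is a generator. A \emph{line} is a two-way infinite induced path of generators with the same tails as $P$.

\begin{lemma}\label{lem:sum}
\begin{enumerate}[label=\rm(\roman*)]
\item Let $\tau$, $f$, $f'$ be generators with $\tau$ adjacent to $f$ and $f'$. Let $y$ be $f+f'$ or $f+f'+\tau$. If there is a walk of generators orthogonal to $y$ which begins with a tail of $P$ and ends at $\tau$, then $y$ is playable.
\item If $r$ is playable, $q(r)=1$, and $f$ is a generator adjacent to $r$, then $f+r$ is a generator.
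\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\varphi(y)=q(y)z$. Start at a zero on the tail, and fire each member of the walk so as to make the next one zero. Finally fire $\tau$ so as to make $f$ zero. The value at $y$ is unchanged, so the value at $f'$ is $q(y)z=Q(f,f')z$. Hence we can fire $f$, then $f'$, and then $\tau$ if it occurs in $y$, each with $z$. These last firings change no value on the walk, so we can undo the earlier ones in reverse order.

(ii) Let $\varphi(f)=\varphi(r)=\alpha$. Fire $r$ with $\alpha$, then $f$ with $z$, then $r$ with $\alpha+z$.
\end{proof}

Given a line $(s_i)$, let $N(y)$ be the set of $i$ such that $s_i$ is adjacent to $y$.

\begin{lemma}\label{lem:fork}
For a line $(s_i)$ and a generator $p$, neither of the following holds.
\begin{enumerate}[label=\rm(F\arabic*)]
\item $N(p)=\{0,1\}$.
\item $N(p)=\{0\}$, and some generator $g$ adjacent to $p$ has no neighbor $s_i$ with $i<0$.
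\end{enumerate}
\end{lemma}
\begin{proof}
Let $\epsilon=1$ for (F1) and $\epsilon=0$ for (F2). Let $b_j=s_{2j-1}+\epsilon s_{2j}$, and define $p_j$ for $j\in\mathbb Z$ by $p_0=p$ and $p_j=p_{j-1}+b_j$. Then $N(p_j)=\{2j,2j+\epsilon\}$, $q(p_j)=0$, and $Q(p_j,p_{j'})=\epsilon$ for $j\ne j'$. For $j>0$, Lemma~\ref{lem:sum}(i) with $f=p_{j-1}$, $\tau=s_{2j-2+\epsilon}$, $f'=s_{2j-1+\epsilon}$, and the walk along the line from the left shows inductively that $p_j$ is a generator. The case $j<0$ is symmetric.

We claim that $y_{j,j'}=p_j+p_{j'}$ is playable for all $j<j'$. Choose $i<j$. Each of the following applications of Lemma~\ref{lem:sum}(i) uses a walk that first follows the line from the left to $s_{2i}$.
\begin{itemize}
\item For (F1), continue to $\tau=p_i$.
\item For (F2) and $j'\le0$, continue to $p_i$ and $\tau=g$. Note that $g$ is adjacent to $p_i$, $p_j$, and $p_{j'}$.
\item For (F2) and $j'>0$, we may assume $j<j'-1$ and use induction on $j'$. Write $y_{j,j'}=y_{j,j'-1}+s_{2j'-1}$, and continue to $y_{i,j'-1}$ and $\tau=s_{2j'-2}$.
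\end{itemize}

By the mirror image of Lemma~\ref{lem:support}, there are a playable sum $y_1$ in the left tail with $\ell(y_1)=0$ and an infinite set $R_1$ of letters of that tail with $F(r,y_1)=1$ for $r\in R_1$. Thin out $R_1$ so that its letters have a common label $\lambda_1$ and, for every $s\in P$, the value $F(r,s)$ equals some $\psi(s)$ for all but finitely many $r\in R_1$.

Similarly, there are a playable sum $y_2$ in the right tail, orthogonal to $y_1$, with $\ell(y_2)=0$ and $\psi(y_2)=F(y_1,y_2)=0$, and an infinite set $R_2$ in that tail on which $F(\cdot,y_2)=1$. We may assume that $\ell$ and $F(\cdot,y_1)$ have constant values $\lambda_2$ and $\beta$ on $R_2$.

Let $z_1=\lambda_1$, $z_2=\lambda_2+\beta\lambda_1$, and $\zeta=y_1\otimes z_1+y_2\otimes z_2$. The state $\varphi=\ell+F(\cdot,\zeta)$ vanishes on all but finitely many letters of $R_1\cup R_2$, and $\varphi(y_i)=q(y_i)z_i$ for $i=1,2$. So we can fire $y_1$ with $z_1$ and then $y_2$ with $z_2$. Firing a zero with $0$ makes the play nonempty. By Lemma~\ref{lem:play}, the decoder is not fragile, a contradiction.
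\end{proof}

A generator $f$ is \emph{pendant at $a$} if $N(f)=\{a\}$. It has \emph{level $a$} if $N(f)$ is $\{a-1,a+1\}$ or $\{a-1,a,a+1\}$. If $f$ has level $a$ on $P$, then replacing $s_a$ by $f$ gives a line $P_f$.

\begin{lemma}\label{lem:local}
A generator with a neighbor on a line is pendant or has a level. If $p$ is pendant at $a$, then every generator adjacent to $p$ has level $a$.
\end{lemma}
\begin{proof}
Let $a$, $b$ be the extreme members of $N(f)$. Then $b\ne a+1$ by (F1). If $b\ge a+3$, then on the line $\ldots,s_a,f,s_b,\ldots$, the generator $p=s_{a+1}$ satisfies (F1), or (F2) with $g=s_{a+2}$. The second statement follows from the first, (F2), and its mirror image.
\end{proof}

\begin{proposition}\label{prop:parallel}
Suppose that a connected fragile decoder is partitioned into two-way infinite induced paths, and each letter has finitely many neighbors on each path. Then the paths can be indexed by a common set $\mathbb Z$ of \emph{levels} so that the following hold.
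\begin{enumerate}[label=\rm(\roman*)]
\item Letters of different levels are adjacent if and only if their levels are consecutive.
\item If a level contains an edge, then every other letter of that level is adjacent to exactly one end of it, and the two neighboring levels contain no edges.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P=(s_i)$ and $P'$ be two of the paths joined by an edge. We apply Lemma~\ref{lem:local} to both.

First, no two letters $g$, $g'$ at distance $2$ on $P'$ have the same level $a$. Otherwise, let $h$, $h'$ follow $g$ on $P'$ away from $g'$. Since $s_{a\pm1}$ are adjacent to $g'$, they are adjacent to neither $h$ nor $h'$. So on $P_g$, the set $N(h)$ is $\{a\}$ or $\{a,a\pm2\}$. In the first case, $h'$ must have level $a$, a contradiction. In the second case, $h$ is pendant at $a\pm2$ on $P_{g'}$ while its neighbor $g$ has level $a$, again a contradiction.

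Hence no letter of $P'$ is pendant on $P$. Let $f$, $f'$ be consecutive on $P'$, where $f$ has level $a$. If $f'$ had no neighbor on $P$, then it would be pendant on $P_f$, and the next letter would have level $a$. So $f'$ has a level, and on $P_f$ we see that it differs from $a$ by at most $1$. Thus all letters of $P'$ have levels. If $f$ and $f'$ both had level $a$, then their other neighbors on $P'$ would be neighbors of $s_a$ at distance $3$. It follows that the levels index $P'$ and that (i) holds for $P$ and $P'$.

Suppose that (i) also holds for $P'=(s_i')$ and $P''=(s_i'')$. If $s_1''$ were not adjacent to $s_0$, then on $P'_{s_0}$ it would be pendant at $2$, although its neighbor $s_0''$ is adjacent to $s'_{-1}$. So $s_i$ is adjacent to $s''_{i\pm1}$ for all $i$. This proves (i) by connectedness.

For (ii), let $f$ be a letter of level $0$ adjacent to $s_0$. By Lemma~\ref{lem:sum}(i) with $\tau=s_0$, the vector $r=f+s_0+s_1$ is playable. We have $q(r)=1$ and $N(r)=\{2\}$. So $e=s_2+r$ is a generator with $N(e)=\{1,2,3\}$. If $t$ is another letter of level $0$, then Lemma~\ref{lem:local} for $P_t$ gives $0=Q(e,t)=Q(f,t)+Q(s_0,t)+1$. This proves the first assertion. If level $1$ contains an edge, then it therefore contains a neighbor $t$ of $s_1$. Then $Q(e,t)=0$, and so $N(e)=\{2,3\}$ on $P_t$, contradicting (F1).
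\end{proof}

\section{Excluding long paths}\label{sec:path}
\begin{proposition}\label{prop:path}
For fixed $k$, the lengths of induced paths in fragile decoders are bounded.
\end{proposition}

Suppose not. By K\H onig's lemma, some fragile decoder has a two-way infinite induced path. Number the elements of $\Sigma$, and choose the path so as to minimize the sum of the largest label at an even position and the largest label at an odd position. Let $P=\{1,\ldots,N\}$ be a hyperfinite segment of it with $N$ infinite.

Informally, words over $P$ describe curves in a rectangle whose top and bottom sides consist of the ends. We first show that almost all ends are glued in pairs along finitely many bands. We then replace the curves on the resulting surface by shorter ones.

\subsection{Arcs, bands, and threads}
Apply Lemma~\ref{lem:classes} to the word $(1\,2\cdots N)^3$ and restrict to its middle third. We obtain finitely many ordered classes of positions on each of which every row $r_e$ changes its value at most once. The place where it changes is the \emph{threshold} of $e$ in that class.

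In a limit, $t'$ \emph{interleaves} a moving letter $t$ if they lie in the same class and $t'^m$ is between $t^{m-2}$ and $t^{m+2}$ for large $m$. Then $t$ and $t'$ have the same neighbors. By \eqref{eq:time}, if $s$ is adjacent to $t$, then the threshold of an end of $s^m$ separates the earlier copies of $t$ from the later ones. This has two consequences.
\begin{itemize}
\item Two neighbors of $s$ in the same class interleave, so they lie on different passes. Hence Proposition~\ref{prop:parallel} applies to each component of a limit.
\item The copies of interleaving letters $t$, $t'$ appear in their class in the order of time or its reverse. Indeed, the two ends of the position $t^m+1$ have their thresholds on the two sides of $t^m$.
\end{itemize}
Two passes of one component are \emph{consecutive} if no extension has a pass of that component between them. At each level, the late end on the earlier pass and the early end on the later pass are then \emph{opposite}.

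\begin{lemma}\label{lem:consec}
Every end of a moving letter has an opposite end in some extension. Opposite ends of level $0$ eventually have the same threshold in the class of each letter of level $\pm1$.
\end{lemma}
\begin{proof}
By symmetry, let $e$ be the late end of $s_0$ on a pass $(s_i)$. Add as letters the positions next to the thresholds of $e$ in all classes. Consider a letter $t$ of level $1$ in any further extension. The added letter on the later side of the threshold in the class of $t$ interleaves $t$ and is later than $e$. It is not later than $t$ if $t$ is later than $e$. Taking $t=s_1$, we see that the component has a pass later than $e$. The earliest such pass is then consecutive to $(s_i)$.

If the thresholds of opposite ends differed for infinitely many $m$, then positions between them would give a letter of level $\pm1$ on a pass in between.
\end{proof}

We now describe opposite ends without reference to limits. An end $e$ of $i$ \emph{faces} an end $e'$ of $j\ne i$ if $r_e+r_{e'}$ is constant on each of the classes of $i\pm1$ and $j\pm1$. It is a \emph{partner} of $e'$ if, in addition, $r_e+r_{e'}$ is constant on the classes of $h\pm1$ whenever $e$ faces an end of $h$.

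If a moving late end faces another end throughout a limit, then by \eqref{eq:time} the latter is the early end of the same level on a later pass of the component. By Lemma~\ref{lem:consec}, it is eventually a partner if it is opposite. Otherwise it is eventually not a partner, because a neighboring letter on the consecutive pass lies between the two thresholds.

This applies to every sequence of distinct ends. So, apart from finitely many exceptions, partnership is a matching of the ends, and moving partners are opposite in every limit. We call the matched pairs \emph{arcs}. For all but finitely many arcs $\{(i,\sigma),(j,\sigma')\}$, we have $|i-j|\ge2$ and there is $d=\pm1$ such that $\{(i+t,\sigma),(j+dt,\sigma')\}$ is an arc for $t=\pm1$. Delete the exceptions. The remaining arcs form finitely many \emph{bands}, which are maximal sequences of this form. We write $a\pm1$ for the arcs next to $a$ in its band. The \emph{threads} are the components of the multigraph on $P$ whose edges are the arcs.

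For an arc $a=\{e,e'\}$ with positions $i$, $j$ and a function $f$ on $P$, let
\[u_a=r_e+r_{e'}\quad\text{and}\quad\partial f(a)=f(i)+f(j).\]
We call $a$ a \emph{gate} if $j$ is next to a threshold of $e$ or $i$ is next to a threshold of $e'$. By the first paragraph of the proof of Lemma~\ref{lem:consec}, applied to these classes, a moving arc is a gate exactly when its two letters are adjacent in the limit. For a gate $g$, let $R_g(a)=\partial u_g(a)+[a=g]$.

\begin{lemma}\label{lem:arcs}
After deleting finitely many arcs, the following hold.
\begin{enumerate}[label=\rm(A\arabic*)]
\item The non-gates $a$ give finitely many functions $u_a$, and the gates $g$ give finitely many functions $R_g$.
\item There are finitely many threads, and each is a path.
\item No thread contains both a gate and an arc that is next to a gate in a band.
\item There is a finite bound on the length of a sequence $g,g+2,g+4,\ldots$ of gates.
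\end{enumerate}
\end{lemma}
\begin{proof}
Let $a$ be a moving arc with letters $s$, $s'$ of level $0$, where $s$ is earlier. By \eqref{eq:time} and Proposition~\ref{prop:parallel}, for every letter $t$ and large $m<m'$, we have $u_{a^m}(t^m)\ne u_{a^{m'}}(t^m)$ if and only if $a$ is a gate and $t$ has level $0$ in its component and is later than $s$. So for a non-gate the two values always agree. For a gate, summing over the two letters of an arc $b$ gives $R_{a^m}(b^m)=R_{a^{m'}}(b^m)$. Now (A1) follows from Lemma~\ref{lem:sep}.

Let $(s_i)$ be a pass. Say that an end is \emph{in range $m$} if its row separates $s_t^m$ from $s_t^{m+1}$ for both $t=\pm1$. A sequence of ends in distinct ranges has level $0$ in an extension. We claim that, for large $m$, the thread leaving the late end of $s_0^m$ stays in range $m$ until it reaches $s_0^{m+1}$. It cannot stay in range forever, because the early end of $s_0^m$ is not in range. Consider the last ends of these initial runs in an extension. Eventually they are on arcs, and their partners are in range by Lemma~\ref{lem:consec}. So the run stops in passing from one end of a position to the other. This position is next to one of $s_{\pm1}^m$, $s_{\pm1}^{m+1}$ and has level $0$. The thread cannot return to its first end in this way, and so the position is $s_0^{m+1}$, as claimed.

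Thus no infinite sequence of positions lies in distinct threads. Deleting an arc from each cycle gives (A2).

Suppose that a thread has infinitely many disjoint subpaths, each containing a gate and an arc next to a gate. Choose gates $g^m$ in order along the thread, and arcs $a^m$ next to gates, with $a^m$ between $g^m$ and $g^{m+1}$. By the claim, $g$ and $a$ have the same level in a limit. So two consecutive levels contain edges, contradicting Proposition~\ref{prop:parallel}. Hence finitely many arcs meet all such subpaths, and deleting them gives (A3).

If (A4) fails, then some limit has two passes whose letters are adjacent at every even level. Adjacent letters have distinct labels. Choosing a letter with the smaller label at every level gives a path that contradicts our choice of $P$, whether or not the parities of the positions on the two passes agree.
\end{proof}

\subsection{Rich words}
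A hyperfinite word over a finite alphabet is \emph{rich} if every finite word in the symbols occurring in it is a subsequence. Equivalently, it has infinitely many disjoint factors containing all these symbols, or it is empty. The following form of Higman's lemma is standard: deleting finitely many places splits any such word into rich factors. Indeed, repeatedly cut off a shortest prefix containing all the symbols. If this stops after finitely many steps, delete the last place of each prefix and use induction on the alphabet.

\begin{lemma}\label{lem:rich}
Consider finitely many hyperfinite words over a finite alphabet, and finitely many disjoint lists of places in them. Let each listed place $g$ have an element $\gamma(g)$ of a finite $2$-group $\Gamma$. Then every finite set of places is contained in a finite set $\mathcal E$ whose deletion splits the words into rich factors and leaves each list with product $1$.
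\end{lemma}
\begin{proof}
Delete the given places, and finitely many more so that the lists, read as words over $\Gamma$, split into rich factors. Divide each factor into $|\Gamma|$ stretches, each containing every symbol of the factor infinitely often. Color a listed place by its stretch and its value of $\gamma$, and add the colors to the original alphabet. Delete finitely many places so that the original words split into rich factors.

Each color still occurs. Choose one place of each color so that, in each rich factor, the parts before, between, and after the chosen places are rich in all its symbols. Deleting any of the chosen places preserves richness.

Consider a factor of a list, and let $\Gamma'$ be the group generated by its symbols. Deleting chosen places $g_1,\ldots,g_r$, taken in list order, multiplies its product on the left by $\tilde\gamma(g_1)\cdots\tilde\gamma(g_r)$, where $\tilde\gamma(g)$ is the conjugate of $\gamma(g)^{-1}$ by the present product before $g$. Since $\Gamma'$ is a $2$-group, conjugates of its generators generate it. So the set of such subproducts grows with each stretch until it equals $\Gamma'$. Hence we can make the product $1$.
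\end{proof}

\subsection{Shortening the bands}
\begin{proof}[Proof of Proposition~\ref{prop:path}]
Orient the threads. Two non-gates have the same \emph{kind} if they have the same $\partial\ell(a)$ and $u_a$. Two gates have the same kind if they have the same $\partial\ell(g)$ and $R_g$, and their functions $u_g$ agree at the first positions of all threads. There are finitely many kinds. Let $\theta(a)$ be the unit vector indexed by the kind of $a$.

\paragraph{Walks.}
We regard a map $X:\{0,\ldots,N+1\}\to\Sigma$ as the walk $(X(i),i\bmod2)$ in the complete bipartite graph on $\Sigma\times\{0,1\}$. It \emph{represents} the state $i\mapsto X(i-1)+X(i+1)$. Firing $i$ is allowed when $X$ backtracks at $i$, and it changes $X(i)$ arbitrarily. Walks are \emph{homotopic} if they differ by inserting and deleting backtracks. Homotopic walks of the same length are joined by a play, because the replacement of $xyxw$ by $xwxw$ lets us move all backtracks to the right.

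For a $\Sigma$-valued function $\pi$ on the arcs, let $\pi^\sigma(i)$ be its value on the arc containing $(i,\sigma)$, or $0$ if there is none. It suffices to find $\pi$ and a walk $\Pi$ such that:
\begin{enumerate}[label=\rm(W\arabic*)]
\item $\sum_a\pi(a)\otimes\theta(a)=0$;
\item $\Pi$ represents $\ell+\sum_a\pi(a)u_a$;
\item $\Pi+\pi^-$ and $\Pi+\pi^+$ are homotopic to a common finite walk.
\end{enumerate}
Indeed, let $\zeta=\pi^++\pi^-$. Then $F(\cdot,\zeta)=\sum_a\pi(a)u_a+Q(\cdot,\pi^-)$, so $\Pi+\pi^-$ represents $\ell+F(\cdot,\zeta)$. By (W3), it has a backtrack, and there is a nonempty play from it with total $\zeta$. By (W1), $(\ell\otimes1)\zeta=\sum_a\partial\ell(a)\otimes\pi(a)=0$. This contradicts fragility by Lemma~\ref{lem:play} and transfer.

\paragraph{Choosing $\pi$ on the gates.}
For a gate $g$, let $\hat g$ be the first non-gate among $g+2,g+4,\ldots$. By (A4), it exists for all but finitely many $g$. Let $c(g)$ and $\theta'(g)$ be the sums of $\partial\ell$ and $\theta$ over the non-gates $g+1,g+3,\ldots,\hat g-1$. On each band, choose a $\Sigma$-valued function $\delta$ such that $\delta(a-1)+\delta(a+1)$ is $\partial\ell(a)$ for a non-gate and $0$ for a gate. Then $\delta(\hat g)=\delta(g)+c(g)$.

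Let $\theta^\circ$ equal $\theta$ on non-gates and $0$ on gates. The \emph{mark} of $a$ consists of its parity in the band, whether it is a gate, $\delta(a)$, and the sums of $\theta^\circ(t)$ and of $\delta(t)\otimes\theta^\circ(t)$ over the arcs $t<a$ of each parity. We read each band as a word whose symbol at $a$ is its mark, together with the mark of $\hat a$ for a gate.

Let $\mathcal S$ be a set of gates $g$ for which $\hat g$ exists. Traverse each thread with three variables $x$, $y$, $E$, initially zero. Write $x(i)$, $y(i)$ for their values at position $i$. When we cross an arc $a$ from position $i$, we let $\pi_0(a)=\partial\ell(a)$ if $a\in\mathcal S$ and $\pi_0(a)=x(i)$ otherwise, and we do the following.
\begin{itemize}
\item Add $\pi_0(a)\otimes\theta(a)$ to $E$.
\item If $a$ is a gate, add $\pi_0(a)$ to $y$.
\item If $a\in\mathcal S$, add $c(a)$ to $x$ and $(\ell(i)+y(i))\otimes\theta'(a)$ to $E$.
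\end{itemize}
Each step is a unitriangular affine map, so the steps lie in a finite $2$-group. We compose maps from left to right. Let $\gamma_1(g)$ and $\gamma_0(g)$ be the steps for $g\in\mathcal S$ and $g\notin\mathcal S$, and let $p(g)$ be the product of the steps before $g$ when $\mathcal S=\emptyset$. Put $\gamma(g)=p(g)\gamma_1(g)\gamma_0(g)^{-1}p(g)^{-1}$. The product of all steps on a thread is $\prod_{g\in\mathcal S}\gamma(g)$ times the product for $\mathcal S=\emptyset$, and the latter fixes $(0,0,0)$.

So Lemma~\ref{lem:rich} gives a finite set $\mathcal E$ of arcs with the following properties. It contains the first and last arcs of all bands and the gates for which $\hat g$ does not exist. It splits the bands into rich \emph{pieces}. For the set $\mathcal S$ of gates outside $\mathcal E$, all three variables are zero at the last position of every thread.

We will have $\pi=\pi_0$ on all gates and on $\mathcal E$. Let $\Pi$ represent $\ell+y$. If (W1) holds, then $\sum_a\pi(a)u_a=y$, because both sides vanish at the first positions of the threads and have the same image under $\partial$. So (W1) implies (W2).

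\paragraph{Filling a piece.}
Fix a first and a second side of each band. For a function $f$ on $P$, write $f(a)$ for its value at the position of $a$ on the first side. Choosing $\pi(a)$ amounts to choosing the \emph{value} $X(a)=\Pi(a)+\pi(a)$. The walks in (W3) then have entries $X(a)$ and $X(a)+\partial\Pi(a)$ at the two ends of $a$.

Consider a piece between $\alpha,\beta\in\mathcal E$. For $a$ in it, $\partial\Pi(a-1)+\partial\Pi(a+1)=\partial(\ell+y)(a)=\delta(a-1)+\delta(a+1)$. So on $[\alpha,\beta]$, the function $\partial\Pi+\delta$ depends only on parity.

Let $a<b$ be arcs in $[\alpha,\beta]$ of opposite parity, with values $v$, $v'$. The \emph{zigzag} gives an arc $t\in[a,b]$ the value
\begin{equation}\label{eq:zig}
X(t)=\begin{cases}v&\text{if }t\equiv a\pmod2,\\ v'+\delta(b)+\delta(t)&\text{if }t\equiv b\pmod2.\end{cases}
\end{equation}
On each side, the resulting walk is constant at every second step, so it is homotopic to the single edge joining its end vertices. At a gate strictly between $a$ and $b$, both walks backtrack. So we may change the value there to obtain $\pi=\pi_0$.

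Let $\omega(a,v;b,v')$ be the sum of $X(t)\otimes\theta^\circ(t)$ over $\min\{a,b\}\le t<\max\{a,b\}$, using \eqref{eq:zig} also when $b<a$. It depends only on $v$, $v'$, and the marks of $a$ and $b$.

A \emph{plan} for the piece is a sequence of marks of alternating parity, each with a value. Its first and last terms are those of $\alpha$ and $\beta$, with their prescribed values. Its other marks are marks of non-gates of the piece. A plan defines a walk on each side, since a mark determines $\partial\Pi$. Its \emph{weight} is the sum of $\omega$ over consecutive terms.

Since the piece is rich, we can place the terms of a finite plan in order on arcs with the same marks and join them by zigzags. This gives values on $[\alpha,\beta]$ for which $\pi=\pi_0$ on the gates, the two walks are homotopic to those of the plan, and $\sum_{\alpha\le t<\beta}X(t)\otimes\theta^\circ(t)$ is the weight of the plan.

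\paragraph{Finding finite plans.}
Let $M=\Pi+x$. We give each piece a hyperfinite plan with one term for each arc $a\in[\alpha,\beta]$. Its value is $M(a)$. Its mark is that of $\hat a$ if $a\in\mathcal S$ and that of $a$ otherwise. The mark of $\hat a$ occurs in the piece by (A4), because the symbol of $a$ occurs there infinitely often.

We have $\partial x(a)=c(a)$ on $\mathcal S$ and $\partial x(a)=0$ elsewhere, and $x$ vanishes at every position with an end on no arc. So substituting these plans for the pieces turns both walks in (W3) into $M$.

For $g\in\mathcal S$, formula \eqref{eq:zig} gives
\[\omega(g-1,v;\hat g,w)+\omega(\hat g,w;g+1,v')=v\otimes\theta(g-1)+(v+v')\otimes\theta'(g).\]
By (A3), $x$ vanishes at $g\pm1$, and so $M(g-1)+M(g+1)=(\ell+y)(g)$. Therefore the weight of the plan is
\begin{equation}\label{eq:weight}
\sum_{\alpha\le t<\beta}M(t)\otimes\theta^\circ(t)+\sum_{g\in\mathcal S,\ \alpha<g<\beta}(\ell+y)(g)\otimes\theta'(g).
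\end{equation}

There are finitely many pieces, marks, and ends outside the pieces. So the statement that there exist plans with the weights \eqref{eq:weight} whose substitution makes the two walks homotopic has only finite parameters. By transfer, it is true for finite plans. Realize these plans as above. Then (W3) holds. Since $M(t)=\Pi(t)+\pi_0(t)$ for non-gates $t$, the sum in (W1) equals the sum of the final values of $E$ over the threads, which is zero. This is the required contradiction.
\end{proof}

\section{Essential vertices are not well-linked}\label{sec:flex}
\subsection{Systems}
A \emph{system} is a finite homogeneous set of letters in a labelled graph such that the arrows make its set $S$ of moving letters weakly connected, and some $x\in S$ has essential copies. Let $C$ be its set of constant letters. Its \emph{frame} $U$ is the span of $S$ modulo the vectors $y$ such that $\ell(y)=0$ and $F(y,t)=F(t,y)=0$ for all $t\in S\cup C$. Its \emph{dimension} is $\dim U$. By Lemma~\ref{lem:acyclic}, $q(x)=0$, and $x$ is adjacent to some letter if $|S|>1$.

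\begin{lemma}\label{lem:dim}
For fixed $k$, the dimensions of systems are bounded.
\end{lemma}
\begin{proof}
We may assume $|S|>1$. A cell over $U$ is \emph{available} if every move on it can be replaced by a play with the same initial state and total on subcells of $S$. A vector is available if its one-vertex cell is. Subcells and concatenations of available cells are available.

Let $I$ be a reversible subcell of an available cell $K$. Let $K/I$ be the cell on $K-I$ whose matrix is the Schur complement of $D[I]$ and whose vectors are
\[y_t'=y_t+D(t,I)D[I]^{-1}y_I.\]
Then $K/I$ is available. Indeed, a move $z$ on it extends uniquely to a move $(z,z_I)$ on $K$. By Lemma~\ref{lem:rev}(ii), repeated moves on $I$ perform the inverse of a move on $I$. From the new state, this inverse has coefficients $z_I+D[I]^{-T}D(K-I,I)^Tz$, so the combined total is $\sum y_t'\otimes z(t)$. In particular, by concatenating $I$ and an available vector $c$, we see that $c+Q(c,y_I)D[I]^{-1}y_I$ is available.

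Let $\Delta$ be the component of $x$ in the adjacency graph of the available vectors, and let $U_0$ be its span. Available vectors outside $\Delta$ are orthogonal to $U_0$.

\begin{claim}
$U_0=U$.
\end{claim}
We identify vertices with their vectors. We show by induction on $n$ that, if the arrows of an available cell have the underlying path $a,t_1,\ldots,t_n$ and $a\in\Delta$, then all $t_i$ are in $U_0$. We may assume that no $t_i$ is in $\Delta$. So both arrows join $a$ and $t_1$. Let $c\in\Delta$ be adjacent to $a$.

If $q(t_1)=1$, let $I=\{t_1\}$. If $q(t_1)=0$, then $\{a,t_1\}$ is reversible, and so $c+t_1$ is available. It is adjacent to $a$, and thus $t_1\in U_0$. In this case we may assume $n\ge2$. Then $t_2$ is orthogonal to $t_1$, and $I=\{t_1,t_2\}$ is reversible. In either case, $K/I$ is a shorter path whose first vector is $a+t_1$ or $a+q(t_2)t_1+t_2$. This vector is adjacent to $c$, so it is in $\Delta$. Hence $I\subseteq U_0$, and induction proves the claim.

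Let $\Delta_0$ be the component of $x$ among the available vectors with $q=0$. An available neighbor $r$ of $a\in\Delta_0$ satisfies $r\in\Delta_0$ or $a+r\in\Delta_0$. So every available vector not orthogonal to the span of $\Delta_0$ lies in that span. Thus $\Delta_0$ spans $U$.

\begin{claim}
In the graph formed by $C$ and a word over $\Delta_0$, every vertex of the word is essential.
\end{claim}
Suppose that a neutral set meets the word. After adding the contribution of $C$ to the labels, Lemma~\ref{lem:play} shows that its coefficients on the word form a nonempty play. Any play with the same initial state and total gives a neutral set as well. At some moment, the state has a zero in $\Delta_0$. Fire along a path from this zero to make $x$ zero, fire $x$ with $0$, and undo these firings. Replacing all moves by plays on subcells of $S$, we obtain a neutral set containing a copy of $x$, a contradiction. This proves the claim.

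So $\Delta_0$ is a connected fragile decoder, and its diameter is bounded by Proposition~\ref{prop:path}. It remains to bound its degrees. Otherwise, in an ultraproduct, some $a\in\Delta_0$ has infinitely many neighbors with the same label. Any two of them are distinguished by a vertex of $C$, or by a letter of $\Delta_0$ placed at the beginning or the end of a word. By Lemma~\ref{lem:sep}, there is a homogeneous sequence of neighbors $b_i$ and such vertices $h_i$ with $A(h_i,b_i)\ne A(h_i,b_j)$ for $i<j$.

In the middle of the word, write the factors $b_{2m+1}\,a\,b_{2m}$ for $m=1,2,\ldots$, and consider the letters $b=(b_{2m})$, $b'=(b_{2m+1})$, $h=(h_{2m})$, and $a$. If $h$ and $b$ are orthogonal, then they form a directed $2$-cycle. Otherwise, each of $b,h,b',a,b$ precedes the next. Both cases contradict the last claim and Lemma~\ref{lem:acyclic}.
\end{proof}

\subsection{Finding a cut}
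\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose not. Then there is a hyperfinite counterexample $(G,X)$ with $X$ infinite. The vertices of $X$ have infinitely many distinct neighborhoods. So by Lemma~\ref{lem:sep}, there is a system of dimension at least $2$ whose letter $x$ has its copies in $X$. Among all counterexamples and all such systems, choose one of maximum dimension, which is possible by Lemma~\ref{lem:dim}.

By saturation, there is a concatenation $W_1,\ldots,W_{2N}$ in $G$ of copies of the cell $S$, with the prescribed adjacency to $C$, where $N$ is infinite. Let $X_1,X_2\subseteq X$ be the sets of copies of $x$ in its two halves. Then $\kappa_G(X_1,X_2)\ge N-k$. Let $W$ be the union of $C$ and these cells.

Extend the label of each vertex outside $W$ by its neighborhood in $W$. Suppose that a vertex $v$ of $G\setminus W$ is in a neutral set for the extended labels. By Lemmas~\ref{lem:link} and~\ref{lem:neutral}, we can delete $v$, possibly after pivoting on such a set, and preserve $\kappa_G(X_1,X_2)$. This leaves $G[W]$ and its labels unchanged. Repeat until $G\setminus W$ is fragile for the extended labels. The resulting graph, still called $G$, is an induced subgraph of a counterexample. So the maximality of $\dim U$ gives the following.

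\begin{claim}\label{cl:max}
Consider a finite homogeneous set in $G$ containing $C$ and a copy of $S$ given by an increasing sequence of cells $W_m$. Then each letter $u$ weakly connected to $S$ has a vector $y\in U$ such that $\ell(u)=\ell(y)$, $F(u,t)=F(y,t)$, and $F(t,u)=F(t,y)$ for all letters $t$ and every representative of $y$.
\end{claim}
Indeed, the letters not connected to $S$ are orthogonal to the connected ones, so we may replace each by one of its copies, regarded as a constant. We obtain a system, in whose frame the span of $S$ already has dimension at least $\dim U$.

\paragraph{Defects.}
An index $m$ is a \emph{defect} of a vertex $v$ if its neighborhoods in $W_m$ and $W_{m+1}$ differ as subsets of $S$. A vertex is \emph{flat} if it has no defect. No vertex of a cell $W_m$ with $1<m<2N$ is flat, because every letter of $S$ meets an arrow. A vertex $v\notin C$ is \emph{regular} if, for some $y_v\in U$, its label and its neighborhoods in $C$, $W_1$, and $W_{2N}$ are those of a vertex with vector $y_v$ placed between $W_1$ and $W_{2N}$. The vector $y_v$ is unique. So the regular vertices form a cell over $U$, with arrows as before. Arrows at flat regular vertices go both ways.

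We say $v$ is \emph{attached} to $m$ if $m$ is a defect of $v$, or if there is a path of arrows $v_0,\ldots,v_r=v$ in which $m$ is a defect of $v_0$ and $v_1,\ldots,v_r$ are flat. Flat vertices have finitely many extended labels. So a long shortest such path would have two distant edges outside $W$ with the same extended labels, and their four vertices would contain a neutral set. Hence there is a finite bound on $r$.

For $1<a<b<c<d<N$, say that $[b,c]$ is \emph{safe in} $[a,d]$ if every vertex $u$ attached to an index in $[b,c]$ satisfies the following.
\begin{enumerate}[label=\rm(S\arabic*)]
\item $u$ is regular and has no defect outside $[a,d]$.
\item If $w$ has no defect in $[a,d]$ and is not both flat and regular, then $A(u,w)$ is the value at $y_u$ of the linear function given by the neighborhood of $w$ in $W_b$.
\end{enumerate}
In (S2), we use a fixed representative of $y_u$.

\begin{claim}
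There are $b_1<b_2<\cdots<N$ with infinite gaps such that $[b_j,b_{j+1}]$ is safe in $[b_{j-1},b_{j+2}]$ for all $j\ge2$.
\end{claim}
Otherwise, by Ramsey's theorem and saturation, there are such a sequence and $d<N$ above all $b_j$ for which no $[b_{2j},b_{2j+1}]$ is safe in $[b_1,d]$. For each $j$, choose a violating vertex $u$, an index $m$ to which it is attached, and an attaching path. Form a homogeneous set from these vertices, $W_m$, $W_{m+1}$, and the constants $C\cup W_1\cup W_{2N}$. We also include the vertex $w$ if (S2) fails, and the cells $W_{m'}$, $W_{m'+1}$ for a defect $m'\notin[b_1,d]$ of each of $u$, $w$ that has one.

Let $S$ be given by $W_m$. The letters of $W_{m+1}$ are connected to $S$ and have the same vectors as their counterparts. So by Claim~\ref{cl:max}, the defect $m$ gives an arrow from $v_0$ to one of these two cells. By the same claim, the arrows of the attaching path are, one after another, arrows of the homogeneous set. Hence $u$ is connected to $S$. A failure of (S2) gives an arrow between $u$ and $w$, so then $w$ is connected to $S$ too.

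Connected letters are regular by Claim~\ref{cl:max}. Suppose that $u$ or $w$ has the defect $m'$. Its values under $F$ do not distinguish $W_{m'}$ from $W_{m'+1}$, so it has an arrow to one of them. That cell is then moving and connected to $S$. It contains two adjacent letters, yet all its letters are orthogonal to $S$. This contradicts Claim~\ref{cl:max}. So (S1) holds, and $w$ would be flat and regular. This contradiction proves the claim.

\paragraph{The cut.}
For $j\ge2$, let $V_j$ be the set of vertices attached to an index in $[b_j,b_{j+1}]$. If $u\in V_j$ and $v\in V_{j'}$ with $j'\ge j+4$, then
\begin{equation}\label{eq:far}
u\ne v\quad\text{and}\quad A(u,v)=F(y_u,y_v).
\end{equation}
This follows from (S1) and (S2) if $u$ or $v$ is not flat. If both are flat and \eqref{eq:far} fails, then the vertex $v_1$ of the attaching path of $v$ is in $V_j$, and its arrow to $v_0$ contradicts the first case.

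If $s,t\in S$ are adjacent, then each copy of $s$ has an arrow to every earlier copy of $t$. All other arrows of $S$ go both ways. So from any vertex of $W_m$ we can reach a copy of $x$ within $|S|$ cells, and conversely. A regular vertex with defect $m$ has arrows to and from $W_m\cup W_{m+1}$. Hence each vertex attached to $m$ reaches, and is reached from, a copy of $x$ within finitely many cells of $W_m$.

Suppose that there is a directed path in $\bigcup V_i$ from $\bigcup_{i\le j}V_i$ to $\bigcup_{i\ge j+10}V_i$. By \eqref{eq:far}, it has a subpath in $V_{j+1}\cup\dots\cup V_{j+12}$ from one of the first three of these sets to one of the last three. Since copies of $x$ reach all much earlier copies in two steps, $V_j\cup\dots\cup V_{j+13}$ contains a directed cycle through a vertex of $X$. If this happens for infinitely many $j$, then \eqref{eq:far} and Lemma~\ref{lem:rev} give a neutral set meeting $X$. So there is no such path for large $j$.

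Fix a large $j$ and let $R=V_2\cup\dots\cup V_{j+40}$. Let $Z_i$ be the set of vertices reachable within $R$ from $V_2\cup\dots\cup V_i$, and let $Z=Z_{j+20}-Z_j$. For $u\in Z$ and $w\notin Z$, the entry $A(u,w)$ depends only on $y_u$ and $w$. For $w\in R$, this holds because no arrow in $R$ leaves $Z_j$ or $Z_{j+20}$. For a flat regular $w\notin R$, it holds because $D(u,w)=0$. For the remaining $w$, it holds by (S2). So $\rho_G(Z)\le|U|$.

The set $Z$ contains $V_{j+10}$, and thus infinitely many vertices of $X_1$. It contains no vertex of $X_2$, except possibly the one in $W_{2N}$. Hence $\kappa_G(X_1,X_2)\le|U|+1+|X_1-Z|<N-k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
By pivoting, we may assume that $H=G[T]$. Deleting $T$ lowers cut-ranks by at most $k$. So by Proposition~\ref{prop:main}, some $x\in X$ is in a neutral set of the labelled graph $G\setminus T$. By Lemma~\ref{lem:neutral}, either $x$ is isolated, or $(G*K)[T]=H$ for a nonsingular set $K\subseteq V(G)-T$ containing $x$. In the latter case, $x$ has a neighbor in $K$, and so $(G*K)\setminus x$ is pivot-equivalent to $G/x$.
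\end{proof}

\section{Testing for a pivot-minor}\label{sec:alg}
Fix a graph $H$ on a $k$-set $T$, and let $\mu$ be given by Proposition~\ref{prop:main}. For a graph $G$ with $T\subseteq V(G)$, a \emph{solution} is a nonsingular set $K\subseteq V(G)-T$ with $(G*K)[T]=H$. A graph is \emph{$p$-unbreakable} if every cut of order at most $\mu$ has a side with at most $p$ vertices.

\subsection{A chain theorem}
For integers $0=h_{-1}<h_0<\dots<h_\mu$, a graph is \emph{$h$-connected} if every cut of order $i\le\mu$ has a side with at most $h_i$ vertices. This can be tested in polynomial time by submodular function minimization.

\begin{lemma}\label{lem:chain}
Suppose that each $h_i$ is sufficiently large in terms of $h_{i-1}$ and $\mu$. Then every $h$-connected graph $G$ with more than $10h_\mu$ vertices has an $h$-connected pivot-minor $G'$ with $1\le|V(G)|-|V(G')|\le h_\mu$.
\end{lemma}
\begin{proof}
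Let $n_i$ be the largest size of the smaller side of a cut of order at most $i$ in $G$. We first show that, for every $v$, one of $G\setminus v$, $G/v$ is \emph{good}: every cut of order $i\le\mu$ has a side of size at most $2n_i$.

Otherwise, let $(X,X')$ and $(Y,Y')$ be violating cuts in the two graphs, of orders $i\le i'$. By Lemma~\ref{lem:link}(i), one of each two opposite corners has order at most $i'$ in $G$, and so size at most $n_{i'}$. These two corners cannot form a side of $(Y,Y')$, so we may assume that they are $X\cap Y$ and $X\cap Y'$. The other two corners have more than $n_{i'}$ vertices, and so order at least $i'+1$. Then $X\cap Y$ and $X\cap Y'$ have order at most $i$, and $|X|\le2n_i$, a contradiction.

So we may assume that $n_j>h_j/4$ for some $j$. Choose the least such $j$ and a set $Z$ of order $j$ and size $n_j$. Let $b=h_{j-1}$, and let $L$ be large in terms of $b$ and $\mu$. We may assume that $|Z|>2Lb+2b+1$.

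Repeatedly remove from $Z$ between $1$ and $b$ vertices, keeping the order at most $j$. If this stops in fewer than $L$ steps at a set $Z_1$, choose $v\in Z_1$ and a good graph $G_1\in\{G\setminus v,G/v\}$, and do the same with $Z_1-\{v\}$ in $G_1$.

\smallskip\noindent\emph{Case 1: Both processes stop in fewer than $L$ steps.}
Let the second stop at $Z_2$. By the choice of $j$, we have $\kappa_{G_1}(Z_2,V(G)-Z_1)=j$. By Lemma~\ref{lem:link}(ii), $G_1$ has a pivot-minor $G'$ on $Z_2\cup(V(G)-Z_1)$ with $\rho_{G'}(Z_2)=j$. Since the rank of the cut is retained, subsets of $V(G)-Z_1$ have the same order in $G'$ as in $G$, and subsets of $Z_2$ have the same order as in $G_1$.

Let $Y\cup P$ have order $i\le\mu$ in $G'$, where $P\subseteq Z_2$ and $Y\cap Z_2=\emptyset$. One of $P$, $Z_2-P$ has more than $b$ vertices, and so order at least $j$. By submodularity, $Y\cup Z_1$ or $Y$, respectively, has order at most $i$ in $G$. So by taking complements we may assume $|Y|\le h_i$. If $P=\emptyset$, we are done. If $|P|>b$, then $|Y\cup Z_1|\le h_i$. Otherwise $\rho_{G'}(Z_2-P)>j$ by the choice of $Z_2$, and submodularity gives $\rho_G(Y)\le i-1$. If $i\ge j$, then $|Y\cup P|\le2h_{i-1}$. If $i<j$, then $\rho_{G'}(Y\cup Z_2)\ge j$ gives $\rho_{G_1}(P)\le i$, and so $|Y\cup P|\le h_{i-1}+h_i/2$. Thus $G'$ is $h$-connected.

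\smallskip\noindent\emph{Case 2: One process takes $L$ steps.}
Then $Z$ contains a chain of $L$ sets of size more than $b$ and order at most $j+1$ in $G$. Every set between two of them has order at least $j$. Split the chain into about $\sqrt L$ consecutive blocks. Either there is a set of order $j$ between the first and last member of each block, or some block has none. In both cases, we obtain a long chain $Z^1\subsetneq\dots\subsetneq Z^n$ of sets of the same order $r=\kappa_G(Z^1,V(G)-Z^n)$.

By Lemma~\ref{lem:link}(ii), we may pivot so that $\rk A[Z^1,V(G)-Z^n]=r$. Fix $r$ columns outside $Z^n$ witnessing this, and let $\Lambda_P$ be their restriction to $P$. They span the columns of every $A[Z^a,V(G)-Z^a]$. For each partition $(P,P')$ of $Z^a$ with $\rk A[P,P']\le\mu$, record $\rk(A[P,P']\ \Lambda_P)$, the relation $\mathcal R$ of Lemma~\ref{lem:block} for $A[P,P']$, $\Lambda_P$, $\Lambda_{P'}$, and the sizes of $P$ and $P'$ truncated at $b+1$. For some $a<a'$, the sets $Z^a$ and $Z^{a'}$ have the same records. Let $G'=G\setminus(Z^{a'}-Z^a)$.

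Let $Y\cup P$ have order $i\le\mu$ in $G'$, with $P\subseteq Z^a$ and $Y\cap Z^a=\emptyset$. Choose $P^*\subseteq Z^{a'}$ with the same record. Then $Y\cup P^*$ has order $i$ in $G$, and by taking complements we may assume $|Y\cup P^*|\le h_i$. If $|P|\le b$, then $|P|=|P^*|$. Otherwise $(Y\cup P^*)\cap Z$ has order at least $j$, so $Y\cup Z$ has order at most $i$ and size at most $h_i$. Thus $G'$ is $h$-connected.
\end{proof}

\subsection{The algorithm}
\begin{lemma}\label{lem:dp}
For every fixed $p$, one can decide in polynomial time whether a graph $G$ with $G\setminus T$ being $p$-unbreakable has a solution.
\end{lemma}
\begin{proof}
Take $h_0\ge p$ and apply Lemma~\ref{lem:chain} repeatedly to $G\setminus T$, finding each step by exhaustive search and performing its pivots in $G$. These pivots avoid $T$, so they do not affect the existence of a solution. We obtain an order $v_1,\ldots,v_n$ of $V(G)-T$ such that each set $B_i=\{v_{i+1},\ldots,v_n\}$ induces a $p'$-unbreakable graph, where $p'=10h_\mu$.

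Let $K$ be the solution whose characteristic vector is lexicographically least. Fix $i$ and let $X=K-B_i$. Every solution in $G[T\cup X\cup B_i]$ contains $X$. So by Lemma~\ref{lem:neutral}, the vertices of $X$ are essential after pivoting on $K$ in this graph. By Proposition~\ref{prop:main}, $X$ has no well-linked subset of size $\mu$ in $G[X\cup B_i]$.

Let $p''=p'+\mu$. We claim that $\rk A[X,B_i]\le4p''$. Suppose that $X'\subseteq X$ indexes more than $4p''$ independent rows. Every cut of $G[X\cup B_i]$ of order at most $\mu$ has a side with at most $p'$ vertices of $B_i$, and so at most $p''$ vertices of $X'$. Call such a side \emph{small}. We construct $Y\subseteq X'$ such that $|Z\cap Y|\le\rho(Z)$ for all small $Z$, starting with $Y=\emptyset$. If $|Y|<\mu$, then by submodularity there is a unique maximal small set of order $|Y|$ containing $Y$. Add to $Y$ a vertex of $X'$ outside it. If a small set $Z$ now violated the condition, then its union with the old $Y$ would contradict maximality. When $|Y|=\mu$, the set $Y$ is well-linked, a contradiction.

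For $i=0,\ldots,n$, we maintain a family of sets $X\subseteq\{v_1,\ldots,v_i\}$ with $\rk A[X,T\cup B_i]\le4p''+k$. Write $A[X,T\cup B_i]=\Lambda B$, where $B$ consists of a basis chosen among its rows. The \emph{signature} of $X$ consists of the vertices indexing $B$, the relation $\{(\alpha\Lambda,\beta):\alpha A[X]=\beta\Lambda^T\}$, and whether $(A[X]\ \Lambda)$ has independent rows. There are polynomially many signatures.

By Lemma~\ref{lem:block}, the signature determines for which $Y\subseteq T\cup B_i$ the set $X\cup Y$ is nonsingular. So it determines which subsets of $B_i$ complete $X$ to a solution. It also determines the ranks arising at later steps. We may therefore keep one set for each signature, and obtain the next family by including or excluding $v_{i+1}$. By the claim, the last family contains a solution if one exists.
\end{proof}

The reduction to unbreakable graphs follows an idea of Lokshtanov, Ramanujan, Saurabh, and Zehavi~\cite{LRSZ}.

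\begin{proof}[Proof of Theorem~\ref{thm:test}]
Suppose that $(G*X)[T]$ is isomorphic to $H$. By pivoting on at most $k$ edges inside $X$, we can make the remaining set to be pivoted disjoint from $T$. We try all such pivots and all placements of $T$. So it suffices to decide whether $G$ has a solution.

Let $r=\mu+k$. A \emph{part} is a graph with a matrix $\Lambda$ that has $r$ columns and a row for each vertex. A \emph{context} is a graph containing $T$, with a matrix $B$ that has $r$ rows and a column for each vertex. We glue a part to a context by using $\Lambda B$ as the adjacency matrix between them. Two parts are \emph{equivalent} if, in every context, both or neither give a graph with a solution. By Lemma~\ref{lem:block}, there are finitely many equivalence classes. Fix a representative of each, and $c$ contexts that distinguish all the classes. Let $s$ bound the sizes of these graphs. They depend only on $H$ and are built into the algorithm.

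If $G\setminus T$ is $3s$-unbreakable, apply Lemma~\ref{lem:dp}. Otherwise, find the smaller side $Z$ of a cut of $G\setminus T$ of order at most $\mu$ with more than $3s$ vertices on each side. Since $\rho_G(Z)\le r$, the graph $G$ is obtained by gluing the part $G[Z]$ to a context. Determine the class of this part by $c$ recursive calls, replace it by its representative, and recurse.

Let $n=|V(G)|$ and $z=|Z|\le n/2$. The running time satisfies $t(n)\le c\,t(4z/3)+t(n-2z/3)+n^{O(1)}$. For a sufficiently large constant $d$, we have $c(4z/3)^d+(n-2z/3)^d\le n^d-zn^{d-1}/3$. Hence $t(n)=O(n^d)$.
\end{proof}

\end{document}
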